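# The gap between ind and dim in metric spaces is unbounded in ZFC

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge1$ we construct, in ZFC, a metrizable space of weight $\aleph_n$ that has a base of clopen sets and covering dimension $n$. All its completions have small inductive dimension at least $n$. We prove that the weight $\aleph_n$ is the least possible. We also construct completely metrizable spaces with $\operatorname{ind}=0$ and $\dim=n$. Gaps larger than one were previously known only for incomplete spaces, under a hypothesis of large cardinal strength. The examples of optimal weight are built from the Brian–Miller partition of $\omega_n^\omega$.

## 1. Introduction

For separable metrizable spaces the dimensions $\operatorname{ind}$, $\operatorname{Ind}$ and $\dim$ agree. For arbitrary metrizable spaces, the Katětov–Morita theorem gives $\operatorname{ind}\le\operatorname{Ind}=\dim$. It is a classical problem to determine how large $\dim-\operatorname{ind}$ can be.

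### Previous results

Roy [16] announced in 1962 a complete metric space with $\operatorname{ind}=0$ and $\dim=1$. Further examples were found by Mrówka, Ostaszewski and Kulesza, including Kulesza's example of weight $\aleph_1$ [7]. None of these ZFC examples has a gap larger than one; see the introduction of [8].

Mrówka [12] constructed a metrizable space $\nu\mu_0$ with $\operatorname{ind}=0$ which, under a hypothesis called $S(\aleph_0)$, has no completion with $\operatorname{ind}=0$. Under the same hypothesis he obtained a gap of two [13], and Kulesza obtained every finite gap [8, 9]. These spaces are not completely metrizable. Dougherty [4] proved that $S(\aleph_0)$ is consistent relative to a large cardinal, that a large cardinal is necessary, and that $S(\aleph_0)$ implies $2^{\aleph_0}>\aleph_\omega$.

To my knowledge, the following questions have remained open.

1. Is there, in ZFC, a metrizable space with $\dim-\operatorname{ind}\ge2$?
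2. Is there, even consistently, a completely metrizable one?
3. Is there, in ZFC, a metrizable space with $\operatorname{ind}=0$ that has no completion with $\operatorname{ind}=0$?

### New results

We answer all three questions positively and determine the optimal weight. Everything below is proved in ZFC.

**Theorem A.** *Let $1\le n<\omega$.*

1. *There is a metrizable space $X_n$ of weight $\aleph_n$ with $\operatorname{ind}X_n=0$ and $\dim X_n=n$. Every completely metrizable space containing $X_n$ has $\operatorname{ind}\ge n$.*
2. *There is a metrizable space $Y_n$ of weight at most $\aleph_{n+1}$ with $\operatorname{ind}Y_n=0$ and $\dim Y_n=n$ such that every completely metrizable space containing $Y_n$ contains a copy of $[0,1]^n$.*

**Theorem B.** *For $1\le n<\omega$ there is a completely metrizable space $Z_n$ of weight at most $\beth_n$ with $\operatorname{ind}Z_n=0$ and $\dim Z_n=n$. Consequently, whenever $0\le m\le n\le\infty$, some completely metrizable space has $\operatorname{ind}=m$ and $\operatorname{Ind}=\dim=n$.*

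**Theorem C.** *Let $n<\omega$, and let $X$ be a paracompact Hausdorff space with $\operatorname{ind}X=0$. If every open cover of $X$ has a subcover of size at most $\aleph_n$, then $\dim X\le n$.*

The case $n=0$ of Theorem C is the classical theorem on Lindelöf spaces. Theorems A and C together give:

**Corollary.** *The least weight of a metrizable space with $\operatorname{ind}=0$ and $\dim=n\ge1$ is exactly $\aleph_n$.*

### Method and credits

We split a base of the $n$-cube into $n+1$ families. We then modify the cube $n+1$ times. Each modification turns the members of one family into unions of clopen sets, without changing $\dim$.

The tool for Theorem A is the key idea of Brian and Miller [3, Theorem 3.5], developed further in [2]. They partition $\kappa^\omega$ into completely metrizable layers according to the supremum of a sequence, and then induct through the cardinals $\omega_n$. A union of stationarily many layers has very large $G_\delta$ supersets, yet it consists of only $\kappa$ complete pieces. The first property preserves dimension. The second lets us perform the next modification at $\kappa^+$, with no assumption on cardinal arithmetic. For Theorem B we keep the same scheme and replace the layers by Lipschitz functions.

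Several other ideas are borrowed.

- Such layers, and their connection with stationary sets, go back to Stone [17], Pol [15], and Fleissner and Kunen [6].
- Coordinates that are discrete in some places and coarser in others are inspired by Mrówka [12]. Forgetting a coordinate over a closed set is as in Laakso's spaces [10].
- Lemma 2.1 is a version of the Kolmogorov–Ostrand covering trick [14].
- The separable case of Section 5 resembles the weakly $n$-dimensional spaces of Kuratowski and of van Mill and Pol [11]. That section also uses the von Neumann–Cellina argument for approximating convex-valued maps.
- The complexes in Section 7 are related to those in Bergfalk's treatment [1] of Mitchell's theorem on the cohomological dimension of $\aleph_n$.

### Conventions and standard facts

Write $I=[0,1]$, let $w(X)$ be the weight of $X$ (taken to be infinite), and put $\operatorname{dist}(x,\emptyset)=\infty$. Ordinals are discrete when regarded as spaces. The unit vectors of $\ell_1(A)$ are denoted $e_a$. A product of two Banach spaces carries the sum norm.

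We use $\dim I^n=n$ and the following facts about metrizable spaces [5, Chapters 1 and 4].

- **(D1)** Both $\operatorname{ind}$ and $\dim$ are monotone under taking subspaces, and they agree on separable spaces.
- **(D2)** A countable union of $F_\sigma$ subspaces with $\dim\le n$ has $\dim\le n$.
- **(D3)** If $Y$ is discrete or $Y=\kappa^\omega$, then $\dim(X\times Y)\le\dim X$.
- **(D4)** The limit of an inverse sequence of spaces with $\dim\le n$ has $\dim\le n$.
- **(D5)** Every space embeds in a completely metrizable space with the same $\dim$.

We also use Lavrentiev's theorem: a homeomorphism between subspaces of completely metrizable spaces extends to a homeomorphism between $G_\delta$ subsets.

## 2. Towers of resolutions

Call a sequence $(Q_j)_{j<\omega}$ of open subsets of a space **tame** if
$$\overline{Q_k}\cap\partial Q_j=\emptyset\qquad\text{whenever }j<k.$$
The boundaries of its terms are then pairwise disjoint. The preimage of a tame sequence under a continuous map is tame.

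**Lemma 2.1.** *For $n\ge1$, the cube $I^n$ has a base that is the union of $n+1$ tame sequences $\mathcal Q_0,\dots,\mathcal Q_n$.*

*Proof.* We construct finite sets $E_i^r\subseteq\mathbb R$ for $0\le i\le n$ and $r<\omega$. They increase with $r$ and are pairwise disjoint for fixed $r$. Start with $E_i^0=\emptyset$.

At stage $r$, enlarge the sets $E_i^r$ to pairwise disjoint finite sets $D_i$, each meeting every subinterval of $I$ of length $2^{-r}$. Choose $\varepsilon>0$ smaller than one third of the distance between any two distinct points of $\bigcup_iD_i$. Put
$$\Gamma_i=D_i+[-\varepsilon,\varepsilon],\qquad E_i^{r+1}=D_i+\{-\varepsilon,0,\varepsilon\}.$$
The sets $\Gamma_i$ are pairwise disjoint, and hence so are the sets $E_i^{r+1}$.

Let $\mathcal Q_i^r$ be the finite family of components of $(I\setminus\Gamma_i)^n$. These are relatively open boxes with sides at most $2^{-r}$ and pairwise disjoint closures. No point in the closure of such a box has a coordinate in $E_i^r$. Every point of its boundary in $I^n$ has a coordinate in $E_i^{r+1}$. Thus listing $\mathcal Q_i^0,\mathcal Q_i^1,\dots$ in this order gives a tame sequence $\mathcal Q_i$.

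Each of the $n$ coordinates of a point of $I^n$ lies in at most one of the $n+1$ sets $\Gamma_i$. So $\bigcup_i\mathcal Q_i^r$ covers $I^n$ for every $r$, and we have a base. ∎

For a space $Z$, let $Z_{\rm cl}$ be the same set with the topology generated by the clopen subsets of $Z$. Call $g:Z\to P$ **cl-continuous** if it is continuous on $Z_{\rm cl}$. A map into a subspace of a product is cl-continuous exactly when all its coordinates are.

Say that a continuous map $\pi:P'\to P$ **resolves** a sequence $(Q_j)$ of open subsets of $P$ if:

- **(R1)** each $\pi^{-1}(Q_j)$ is a union of clopen subsets of $P'$;
- **(R2)** whenever $g:Z\to P'$ is continuous and $\pi g$ is cl-continuous, $g$ is cl-continuous.

**Lemma 2.2.** *Suppose that in*
$$I^n=P_0\longleftarrow P_1\longleftarrow\cdots\longleftarrow P_{n+1}$$
*each map $P_{i+1}\to P_i$ resolves the preimage of $\mathcal Q_i$ in $P_i$. Then $P_{n+1}$ has a base of clopen sets.*

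*Proof.* By (R1), the preimage in $P_{n+1}$ of each member of the base $\bigcup_i\mathcal Q_i$ is a union of clopen sets. So $P_{n+1}\to P_0$ is cl-continuous. By (R2) and induction, each map $P_{n+1}\to P_i$ is cl-continuous. For $i=n+1$ this map is the identity. ∎

## 3. The layers of $\kappa^\omega$

In this section and the next, $\kappa$ is a regular uncountable cardinal and $M=\kappa^\omega$. For $s\in\kappa^{<\omega}$, let $[s]$ be the set of extensions of $s$ in $M$.

For $\beta<\kappa$ of cofinality $\omega$, consider the Brian–Miller layer
$$M_\beta=\beta^\omega\setminus\bigcup_{\gamma<\beta}\gamma^\omega .$$
It consists of the sequences whose range is a cofinal subset of $\beta$. The layers are nonempty and pairwise disjoint. Each is a $G_\delta$ in $M$, since the sets $\gamma^\omega$ are closed and countably many $\gamma$ suffice in the union.

Fix disjoint stationary sets $S,T\subseteq\{\beta<\kappa:\operatorname{cf}\beta=\omega\}$. Choose $b_\beta\in M_\beta$ for each $\beta\in T$, and put
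$$W=\bigcup_{\beta\in S}M_\beta,\qquad B=\{b_\beta:\beta\in T\}.$$
Then $W\cap B=\emptyset$ and $|B|=\kappa$.

Call a metrizable space **$\kappa$-small** if it has weight less than $\kappa$ and is a union of fewer than $\kappa$ completely metrizable subspaces. This property passes to closed subspaces.

**Lemma 3.1.** *Let $P$ be $\kappa$-small, and let $O$ be a $G_\delta$ subset of $P\times M$ containing $P\times W$. Then $P\times\{b\}\subseteq O$ for some $b\in B$.*

*Proof.* We show that
$$T_0=\{\beta\in T:P\times\{b_\beta\}\not\subseteq O\}$$
is nonstationary. A union of fewer than $\kappa$ nonstationary sets is nonstationary. So we may assume that $P$ is a complete metric space and that $O$ is open.

Suppose $T_0$ is stationary. For $\beta\in T_0$ choose $z_\beta=(p_\beta,b_\beta)\notin O$. Fix a base $\mathcal V$ of $P$ with $|\mathcal V|<\kappa$. A *box* is a set $V\times[s]$ with $V\in\mathcal V$ and $s\in\kappa^{<\omega}$. Call a box *heavy* if it contains $z_\beta$ for stationarily many $\beta\in T_0$. Let $T_1$ be the set of $\beta\in T_0$ such that every box containing $z_\beta$ is heavy.

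We claim that $T_0\setminus T_1$ is nonstationary. For each $\beta$ in this set, choose a box $V_\beta\times[s_\beta]\ni z_\beta$ that is not heavy. Then $s_\beta\in\gamma_\beta^{<\omega}$ for some $\gamma_\beta<\beta$. If the set were stationary, Fodor's lemma would make $\gamma_\beta$ constant on a stationary subset. Fewer than $\kappa$ boxes are chosen on that subset, so one of them is chosen stationarily often. That box is heavy, a contradiction.

In particular, heavy boxes exist. Moreover:

$(*)$ *Given a heavy box $V\times[s]$, an ordinal $\eta<\kappa$ and $k<\omega$, there is a heavy box $V'\times[s']$ such that $\overline{V'}\subseteq V$, $\operatorname{diam}V'\le2^{-k}$, and $s'$ properly extends $s$ and has an entry above $\eta$.*

Indeed, take $\beta\in T_1$ above $\eta$ with $z_\beta\in V\times[s]$. The range of $b_\beta$ is cofinal in $\beta$, so any sufficiently small box around $z_\beta$ works.

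Fix a choice of $(V',s')$ for each $(V,s,\eta,k)$. For each $\gamma<\kappa$ there are fewer than $\kappa$ such quadruples with $s\in\gamma^{<\omega}$ and $\eta<\gamma$. Hence there is a club of $\beta<\kappa$ such that $s'\in\beta^{<\omega}$ whenever $s\in\beta^{<\omega}$ and $\eta<\beta$. Choose $\beta\in S$ in this club, large enough that some heavy box $V_0\times[s_0]$ has $s_0\in\beta^{<\omega}$.

Apply $(*)$ repeatedly along a sequence $(\eta_k)$ cofinal in $\beta$. By completeness, the resulting heavy boxes $V_k\times[s_k]$ shrink to a point $(p,x)$, and $x=\bigcup_ks_k\in M_\beta\subseteq W$. Each of these boxes meets the closed complement of $O$. So $(p,x)\notin O$, contradicting $P\times W\subseteq O$. ∎

## 4. A resolution built from layers

**Proposition 4.1.** *Let $P$ be a nonempty $\kappa$-small space and $(Q_j)$ a tame sequence in $P$. There are a $\kappa^+$-small space $P'$ and a surjection $\pi:P'\to P$ resolving $(Q_j)$ such that:*

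1. *$\dim P'\le\dim P$;*
2. *every completely metrizable space containing a copy of $P'$ contains a copy of $P$.*

*Proof.* Identify $M$ with a subset of the unit sphere of $\ell_1(\kappa^{<\omega})$ by
$$m\longmapsto\sum_{k\ge1}2^{-k}e_{m\restriction k}.$$
Two sequences whose longest common initial segment has length $l$ are then at distance $2^{1-l}$. This is a complete compatible metric on $M$, so $M$ is closed in $\ell_1(\kappa^{<\omega})$. Let $E=\ell_1(\kappa^{<\omega})\times\ell_1(B)$.

Fix a compatible metric on $P$ and put
$$\varphi_j(p)=\min\Big\{1,\operatorname{dist}\Big(p,\bigcup_{k<j}\partial Q_k\Big)\Big\},\qquad \psi_j(p)=\min\{1,\operatorname{dist}(p,P\setminus Q_j)\}.$$
The function $\psi_j$ is positive exactly on $Q_j$. By tameness,
$$\varphi_j>0\text{ on }\overline{Q_j},\qquad\text{and}\qquad\varphi_k=\psi_k=0\text{ on }\partial Q_j\text{ for }k>j.\tag{1}$$

For $p\in P$ and $m\in M$, subject to $m\in B$ if $p\in Q_j$, define
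$$y_j(p,m)=\big(\varphi_j(p)\,m,\ \psi_j(p)\,e_m\big)\in E.$$
The second entry is read as $0$ when $p\notin Q_j$. Let $\widehat P\subseteq P\times E^\omega$ be the set of all points
$$\big(p,(y_j(p,m_j))_{j<\omega}\big),$$
where the *labels* $m_j$ obey this restriction. On the open subset of $\widehat P$ where $\varphi_j(p)>0$, the label $m_j\in M$ is a well-defined continuous function of the point. Where $\varphi_j(p)=0$, the $j$th coordinate is $0$ whatever the label.

Finally, let
$$P'=\{x\in\widehat P:\ m_j\in W\text{ whenever }p\in\partial Q_j\},$$
and let $\pi$ be the projection onto $P$.

**Step 1: $\widehat P$ is closed in $P\times E^\omega$.** Consider a convergent sequence in $\widehat P$ whose limit lies over $p$, and fix $j$. If $p\in Q_j$, then $\psi_j(p)>0$, so the unit vectors $e_{m_j}$ converge along the sequence. Thus the $j$th labels are eventually equal to a single $b\in B$, and the $j$th coordinate of the limit is $y_j(p,b)$.

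If $p\notin Q_j$, the second entry of that coordinate is $0$. The first entry is $\varphi_j(p)m$ for some $m\in M$, because $M$ is closed and bounded.

**Step 2: $P'$ is $\kappa^+$-small.** Clearly $w(P')\le\kappa$. Let $C\subseteq P$ be completely metrizable. By Step 1, the part $\widehat C$ of $\widehat P$ over $C$ is completely metrizable. Since the boundaries $\partial Q_j$ are pairwise disjoint, $P'\cap\widehat C$ is the union of the sets
$$\Big\{x\in\widehat C:p\notin\bigcup_j\partial Q_j\Big\}\quad\text{and}\quad\{x\in\widehat C:p\in\partial Q_j,\ m_j\in M_\beta\}\quad(j<\omega,\ \beta\in S).$$
Each is a $G_\delta$ in $\widehat C$. Fewer than $\kappa$ sets $C$ cover $P$, so $P'$ is a union of at most $\kappa$ completely metrizable subspaces.

**Step 3: (R1).** The set $\pi^{-1}(Q_j)$ is the union of the *cells*
$$C_{j,b}=\{x\in P':p\in Q_j,\ m_j=b\},\qquad b\in B.$$
A cell is open, since it is the set where the coefficient of $e_b$ in the second entry of the $j$th coordinate is positive.

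Suppose $x\in P'$ is in the closure of $C_{j,b}$. Then $p\in\overline{Q_j}$, so $\varphi_j(p)>0$, and $m_j=b$ by continuity. As $b\notin W$, we have $p\notin\partial Q_j$. Hence $p\in Q_j$ and $x\in C_{j,b}$. So the cells are clopen.

**Step 4: (R2).** Let $g:Z\to P'$ be continuous with $\pi g$ cl-continuous. Fix $j$ and $z\in Z$, and put $p=\pi g(z)$. We check that the $j$th coordinate of $g$ is continuous at $z$ as a map on $Z_{\rm cl}$.

The first entry has norm $\varphi_j\pi g$, which settles the case $\varphi_j(p)=0$. If $\varphi_j(p)>0$, take a clopen neighbourhood $C$ of $z$ on which $\varphi_j\pi g>0$. The map $m_jg:C\to M$ is continuous, and it is cl-continuous because $M$ has a clopen base. So the first entry $(\varphi_j\pi g)(m_jg)$ is cl-continuous on $C$.

The second entry has norm $\psi_j\pi g$, which settles the case $p\notin Q_j$. If $p\in Q_j$, then $g(z)$ lies in a cell $C_{j,b}$. On the clopen set $g^{-1}(C_{j,b})$ the second entry is $(\psi_j\pi g)e_b$, which is cl-continuous.

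**Step 5: $\dim P'\le\dim P$.** Let $R_k$ be the projection of $P'$ to $P\times E^k$, so that $R_0=P$. The space $R_{k+1}$ is the union of its three $F_\sigma$ parts lying over
$$Q_k,\qquad\{\varphi_k>0\}\setminus Q_k,\qquad\{\varphi_k=0\}.$$
They embed, respectively, in $R_k\times B$ with $B$ discrete, in $R_k\times M$, and in $R_k$. By (D1)–(D3), $\dim R_{k+1}\le\dim R_k$. Since $P'$ embeds in $\varprojlim R_k$, (D4) gives the bound.

**Step 6: every $G_\delta$ set $O$ of $\widehat P$ containing $P'$ contains a copy of $P$.** We choose $c_j\in B$ by recursion. Given $c_0,\dots,c_{j-1}$, define $\theta_j:\partial Q_j\times M\to\widehat P$ by
$$\theta_j(p,m)=\big(p,\ y_0(p,c_0),\dots,y_{j-1}(p,c_{j-1}),\ (\varphi_j(p)m,0),\ 0,0,\dots\big).$$
This map is continuous, and it takes values in $\widehat P$ by (1). A point of $\partial Q_j$ lies on no other boundary, so $\theta_j(\partial Q_j\times W)\subseteq P'$. Lemma 3.1, applied to the $\kappa$-small space $\partial Q_j$ and the set $\theta_j^{-1}(O)$, gives $c_j\in B$ with
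$$\theta_j(p,c_j)\in O\qquad\text{for all }p\in\partial Q_j.$$

Now put $\sigma(p)=(p,(y_j(p,c_j))_j)$. This is a continuous section of $\widehat P\to P$, hence an embedding. If $p$ lies on no boundary $\partial Q_j$, then $\sigma(p)\in P'\subseteq O$. If $p\in\partial Q_j$, then $\sigma(p)=\theta_j(p,c_j)\in O$ by (1).

**Step 7: assertion 2.** Suppose $P'$ embeds in a completely metrizable space $N$. Apply Lavrentiev's theorem to $N$ and a completion of $\widehat P$. It extends the embedding to an embedding of a $G_\delta$ subset of $\widehat P$ containing $P'$. By Step 6, $N$ contains a copy of $P$. ∎

## 5. A complete resolution

Here each $Q_j$ is replaced by many copies of itself, placed at positive heights above $P$. The heights are Lipschitz functions. Their equicontinuity gives (R2), and the availability of arbitrarily small heights preserves $\dim$.

**Proposition 5.1.** *Let $P$ be a nonempty completely metrizable space and $(Q_j)$ a tame sequence in $P$. There are a completely metrizable space $P'$ and a surjection $\pi:P'\to P$ resolving $(Q_j)$ such that $\dim P'=\dim P$ and $w(P')\le2^{w(P)}$. If $P$ is compact, $P'$ can be taken separable.*

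*Proof.* Fix a compatible metric on $P$, and define $\psi_j$ as in Section 4. Let $H$ be the set of all $1$-Lipschitz functions $P\to(0,1]$. If $P$ is compact, let $H$ consist instead of the constants $1/k$, $k\ge1$. In both cases $|H|\le2^{w(P)}$, and every positive $1$-Lipschitz function lies above a member of $H$.

Let $E=\mathbb R\times\ell_1(H)$. For $p\in P$ and $h\in H$ put
$$y_j(p,h)=\begin{cases}(h(p),\ \psi_j(p)e_h)&\text{if }p\in Q_j,\\ (0,0)&\text{if }p\notin Q_j.\end{cases}$$
Define
$$P'=\big\{\big(p,(y_j(p,h_j))_{j<\omega}\big):p\in P,\ (h_j)\in H^\omega\big\}\subseteq P\times E^\omega,$$
and let $\pi$ be the projection onto $P$. The assertions about weight are immediate. Write points of $P\times E^\omega$ as $(p,(r_j,v_j)_j)$, and call $r_j$ the $j$th *height*.

**Step 1: $P'$ is completely metrizable.** Let $(p,(r_j,v_j)_j)$ be the limit of a sequence in $P'$. If $p\in Q_j$, then $\psi_j(p)>0$, so the labels $h_j$ along the sequence are eventually equal to a single $h$. Thus $(r_j,v_j)=y_j(p,h)$. If $p\notin Q_j$, then $v_j=0$ and $r_j\ge0$.

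So $P'$ is obtained from its closure by deleting the $F_\sigma$ set $\bigcup_j\{p\notin Q_j,\ r_j>0\}$. Hence it is a $G_\delta$ in $P\times E^\omega$.

**Step 2: (R1).** Let $C_{j,h}$ be the set of points of $P'$ at which the coefficient of $e_h$ in $v_j$ is positive. For fixed $j$, these *cells* are open and pairwise disjoint, and
$$\bigcup_{h\in H}C_{j,h}=\pi^{-1}(Q_j)=\{x\in P':r_j>0\}.\tag{2}$$
A point of $P'$ in the closure of $C_{j,h}$ has $r_j=h(p)>0$. By (2) it lies in some open cell $C_{j,h'}$, and disjointness forces $h'=h$. So the cells are clopen.

**Step 3: (R2).** Let $g:Z\to P'$ be continuous with $\pi g$ cl-continuous. Fix $j$ and $z\in Z$, and put $p=\pi g(z)$. If $g(z)\in C_{j,h}$, then on the clopen set $g^{-1}(C_{j,h})$ the $j$th coordinate of $g$ is $(h\pi g,(\psi_j\pi g)e_h)$, which is cl-continuous.

Otherwise $p\notin Q_j$, and the $j$th coordinate of $g(z)$ is $0$. Given $\varepsilon>0$, choose a clopen $C\ni z$ that $\pi g$ maps into the $\varepsilon$-ball around $p$. Put
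$$U=\bigcup\{C_{j,h}:h(p)>2\varepsilon\},\qquad D=C\cap g^{-1}(U).$$
The set $D$ is open. We claim it is also closed. By the Lipschitz condition, $r_jg\ge\varepsilon$ on $D$, and hence on $\overline D$. So for $z'\in\overline D$, the point $g(z')$ lies in a cell $C_{j,h}$ by (2). This open cell meets $U$ and is therefore contained in $U$. As $z'\in C$, we get $z'\in D$.

Thus $C\setminus D$ is a clopen neighbourhood of $z$. On it we have $0\le r_jg\le3\varepsilon$, again by the Lipschitz condition, and $\|v_jg\|=\psi_j\pi g\le\varepsilon$. So the $j$th coordinate of $g$ is continuous at $z$ on $Z_{\rm cl}$.

**Step 4: $\dim P'\le\dim P$.** Let $R_k$ be the projection of $P'$ to $P\times E^k$. The part of $R_{k+1}$ over $Q_k$ embeds in $R_k\times H$ with $H$ discrete. The part over $P\setminus Q_k$ embeds in $R_k$. Both parts are $F_\sigma$, so (D1)–(D4) apply as before.

**Step 5: every open set $O$ with $P'\subseteq O\subseteq P\times E^\omega$ contains the graph of a continuous map $\sigma:P\to E^\omega$.**

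Let $u_j\in E^\omega$ have $j$th height $1$ and all other entries $0$. We choose $h_j\in H$ by recursion. Given $h_0,\dots,h_{j-1}$, define for $p\in\partial Q_j$
$$s_j(p)=\big(y_0(p,h_0),\dots,y_{j-1}(p,h_{j-1}),0,0,\dots\big).$$
By tameness, $p\notin Q_k$ for $k\ge j$, so $(p,s_j(p))\in P'$. Each $y_k(\cdot,h_k)$ is continuous at all points outside $\partial Q_k$, so $s_j$ is continuous on $\partial Q_j$. Therefore
$$F_j=\{(p,r)\in\partial Q_j\times I:(p,s_j(p)+ru_j)\notin O\}$$
is closed in $P\times I$ and misses $P\times\{0\}$.

Give $P\times I$ the sum metric. The function $p\mapsto\frac12\min\{1,\operatorname{dist}((p,0),F_j)\}$ is positive and $1$-Lipschitz on $P$. Choose $h_j\in H$ below it. Then
$$(p,s_j(p)+ru_j)\in O\qquad\text{whenever }p\in\partial Q_j\text{ and }0\le r\le h_j(p).\tag{3}$$

Let $s(p)=(y_j(p,h_j))_j$. This map need not be continuous, but it has the following property.

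$(**)$ *Every $p\in P$ has an open neighbourhood $V_p$ for which there is a convex set $N_p\subseteq E^\omega$ with $s(V_p)\subseteq N_p$ and $V_p\times N_p\subseteq O$.*

If $p$ lies on no boundary $\partial Q_j$, then $s$ is continuous at $p$ and $(p,s(p))\in O$. In this case $(**)$ follows from local convexity of $E^\omega$.

If $p\in\partial Q_j$, then $s(p)=s_j(p)$. Let $J$ be the segment from $s(p)$ to $s(p)+h_j(p)u_j$. By (3) and compactness, there are an open set $V\ni p$ and a convex open neighbourhood $N$ of $0$ with $V\times(J+N)\subseteq O$. Every entry of $s$ other than the $j$th height is continuous at $p$, and the $j$th height of $s(q)$ is either $0$ or $h_j(q)$. So $s(q)\in J+N$ for all $q$ near $p$. Take $N_p=J+N$ and shrink $V$. This proves $(**)$.

By paracompactness, $\{V_p\}$ has an open star refinement. Take a locally finite partition of unity $(f_a)$ subordinate to that refinement, and choose points $q_a$ with $f_a(q_a)>0$. The map
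$$\sigma(q)=\sum_af_a(q)\,s(q_a)$$
is continuous. Given $q$, a single $V_p$ contains $q$ and all $q_a$ with $f_a(q)>0$. By convexity, $(q,\sigma(q))\in V_p\times N_p\subseteq O$.

**Step 6: $\dim P\le\dim P'$.** We may assume $d=\dim P'<\infty$. Let $A_1,\dots,A_k$ be an open cover of $P$. Choose open sets $U_i\subseteq\pi^{-1}(A_i)$ of $P'$ that cover $P'$, with each point in at most $d+1$ of them. Using a compatible metric on $P\times E^\omega$, put
$$\widetilde U_i=\{x\in A_i\times E^\omega:\operatorname{dist}(x,U_i)<\operatorname{dist}(x,P'\setminus U_i)\}.$$
This is an open set containing $U_i$.

Suppose $x\in\bigcap_{i\in L}\widetilde U_i$. Then $\operatorname{dist}(x,P')<\min_{i\in L}\operatorname{dist}(x,P'\setminus U_i)$, so some point of $P'$ lies in $\bigcap_{i\in L}U_i$. Hence each point lies in at most $d+1$ of the sets $\widetilde U_i$.

Apply Step 5 to $O=\bigcup_i\widetilde U_i$. The open sets $\{p:(p,\sigma(p))\in\widetilde U_i\}\subseteq A_i$ cover $P$, and each point lies in at most $d+1$ of them. Thus $\dim P\le d$. ∎

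## 6. Proofs of Theorems A and B

In each case we build a tower as in Lemma 2.2. The preimage of $\mathcal Q_i$ in $P_i$ is tame, so the propositions apply. The top space $P_{n+1}$ is nonempty and has $\operatorname{ind}=0$.

**Proof of Theorem A(1).** Obtain $P_1$ from $P_0=I^n$ by Proposition 5.1. It is separable and completely metrizable, hence $\omega_1$-small, and $\operatorname{ind}P_1=\dim P_1=n$. For $i=1,\dots,n$, obtain $P_{i+1}$ from $P_i$ by Proposition 4.1 with $\kappa=\omega_i$. Then $P_{i+1}$ is $\omega_{i+1}$-small, so the recursion continues.

Let $X_n=P_{n+1}$. We have $w(X_n)\le\aleph_n$ and $\dim X_n\le n$. A completely metrizable space containing $X_n$ contains, successively, copies of $P_n,\dots,P_1$. By (D1), it has $\operatorname{ind}\ge n$ and $\dim\ge n$. Now (D5) gives $\dim X_n=n$. Theorem C, proved independently below, shows that $w(X_n)=\aleph_n$. ∎

**Proof of Theorem A(2).** For $i=0,\dots,n$, obtain $P_{i+1}$ from $P_i$ by Proposition 4.1 with $\kappa=\omega_{i+1}$. Let $Y_n=P_{n+1}$. Then $w(Y_n)\le\aleph_{n+1}$ and $\dim Y_n\le n$. Every completely metrizable space containing $Y_n$ contains a copy of $P_0=I^n$, so $\dim Y_n=n$ by (D5). ∎

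**Proof of Theorem B.** Use Proposition 5.1 at every stage, and let $Z_n=P_{n+1}$. Each $P_i$ is completely metrizable with $\dim P_i=n$. Since $P_1$ is separable, induction gives $w(P_{i+1})\le\beth_i$.

For the last assertion, let $Z_0$ be a point and let $Z_\infty$ be the topological sum of the spaces $Z_n$, $n<\omega$. For $0\le m\le n\le\infty$, the sum $Z_n\oplus I^m$ has $\operatorname{ind}=m$ and $\dim=n$. Here $I^\infty$ is the Hilbert cube. ∎

## 7. Proof of Theorem C

The classical proof for $n=0$ assigns to each point the first member of a countable clopen cover that contains it. For a cover of size $\aleph_n$, we replace this first member by a contractible complex of dimension at most $n$.

A *complex* is a family of finite sets that contains $\emptyset$ and is closed under subsets. Its geometric realization $|K|$ has the weak topology, so every compact subset lies in a finite subcomplex. We identify the power set of $A$ with the compact space $2^A$.

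**Lemma 7.1.** *Let $|A|\le\aleph_n$. One can assign to each $S\subseteq A$ a complex $K(S)$ of subsets of $S$ so that:*

- *(a) $K(S)$ contains every subset of $S$ of size at most $n$, and no set of size greater than $n+1$;*
- *(b) $|K(S)|$ is contractible if $S\ne\emptyset$;*
- *(c) for each finite $F\subseteq A$, the set $\{S:F\in K(S)\}$ is clopen in $2^A$.*

*Proof.* For $n=0$, well-order $A$ in type at most $\omega$. Put $K(\emptyset)=\{\emptyset\}$, and $K(S)=\{\emptyset,\{\min S\}\}$ otherwise. Property (c) holds because each element has finitely many predecessors.

Assume the lemma for $n$, and let $|A|\le\aleph_{n+1}$. Well-order $A$ in type at most $\omega_{n+1}$. The set $A_a$ of predecessors of $a$ has size at most $\aleph_n$. Let $K_a$ be an assignment for $A_a$ given by the inductive hypothesis. Define
$$K(S)=\{\emptyset\}\cup\{F\cup\{a\}:a\in S,\ F\in K_a(S\cap A_a)\}.$$
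A nonempty finite set $F$ with maximum $a$ belongs to $K(S)$ exactly when $a\in S$ and $F\setminus\{a\}\in K_a(S\cap A_a)$. This gives (a) and (c) for $n+1$. Property (a) also shows that $K(S)$ is closed under subsets.

For (b), let $K_{<a}$ and $K_{\le a}$ be the subcomplexes of $K(S)$ spanned by the vertices $<a$ and $\le a$. A nonempty increasing union of contractible subcomplexes has trivial homotopy groups, so it is contractible by Whitehead's theorem. It therefore suffices to show, by induction on $a\in S$, that $K_{\le a}$ is contractible.

For $a=\min S$ it is a point. For later $a$, the complex $K_{<a}$ is contractible by the preceding remark. By (a), it contains the contractible complex $K_a(S\cap A_a)$. The complex $K_{\le a}$ is obtained from $K_{<a}$ by attaching the cone with vertex $a$ over this subcomplex. Attaching a cone over a contractible subcomplex preserves the homotopy type. ∎

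**Proof of Theorem C.** Every open cover of $X$ is refined by a clopen cover $\{C_a:a\in A\}$ with $|A|\le\aleph_n$. It suffices to find open sets $V_a\subseteq C_a$ that cover $X$, with each point in at most $n+1$ of them.

Take $K$ from Lemma 7.1, and regard every $|K(S)|$ as a subset of the full simplex on $A$. For nonempty finite $F\subseteq A$, let $\Delta_F$ be the simplex spanned by $F$, and let $\Omega_F=\{S\in2^A:F\subseteq S\}$. We construct continuous maps
$$g_{F,S}:\Delta_F\to|K(S)|\qquad(S\in\Omega_F)$$
such that:

- (i) $g_{F,S}$ extends $g_{F',S}$ whenever $\emptyset\ne F'\subseteq F$;
- (ii) the assignment $S\mapsto g_{F,S}$ is locally constant on $\Omega_F$.

Proceed by induction on $|F|$. For $S\in\Omega_F$, the maps on the proper faces combine to a map $\partial\Delta_F\to|K(S)|$, which is locally constant in $S$. (For $|F|=1$ it is the empty map.) By (b), this map extends over $\Delta_F$. The image of the extension lies in a finite subcomplex of $K(S)$. By (c), the same extension therefore works for all $S'$ in a clopen neighbourhood of $S$ in $\Omega_F$. By compactness, $\Omega_F$ has a finite clopen partition such that a single extension works on each piece. This defines the maps $g_{F,S}$.

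Put $S(x)=\{a:x\in C_a\}$. Since the sets $C_a$ are clopen, $x\mapsto S(x)$ is a continuous map $X\to2^A$. By paracompactness, there is a partition of unity $u=(u_a)_{a\in A}$ whose closed supports form a locally finite family and satisfy $\operatorname{supp}u_a\subseteq C_a$. Let $F(x)=\{a:x\in\operatorname{supp}u_a\}$. This is a nonempty finite subset of $S(x)$, and $u(x)\in\Delta_{F(x)}$. Define
$$g(x)=g_{F(x),S(x)}(u(x))\in|K(S(x))|.$$

For all $x'$ sufficiently near $x$ we have $F(x')\subseteq F(x)\subseteq S(x')$. Shrinking the neighbourhood and using (i) and (ii), we obtain
$$g(x')=g_{F(x),S(x')}(u(x'))=g_{F(x),S(x)}(u(x')).$$
So $g$ is continuous.

Let $V_a$ be the set of $x$ for which the $a$th barycentric coordinate of $g(x)$ is positive. These sets are open and cover $X$. For each $x$, the set $\{a:x\in V_a\}$ belongs to $K(S(x))$. It is therefore contained in $S(x)$ and has at most $n+1$ elements. Hence $V_a\subseteq C_a$, and $\dim X\le n$. ∎

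**Remark.** Under GCH, Theorem C shows that the complete spaces $Z_n$ also have optimal weight. For $n\ge2$, I do not know whether ZFC provides a completely metrizable example of weight $\aleph_n$.
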